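\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumerate}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Fu}{F^*}
\newcommand{\card}[1]{\left|{#1}\right|}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{An asymptotic formula for the crosscorrelation of an arbitrary pair of m-sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
The crosscorrelation of two maximum length linear recursive sequences of length $q-1$ is determined up to an error of $q^{9/10+o(1)}$, uniformly in the decimation $d$, the shift, and the characteristic $p$.  Its largest magnitude is $g+O(q^{9/10+o(1)})$, where $g$ is the largest of the numbers $\gcd(dp^l-1,q-1)$.  This also determines, up to the same error, the nonlinearity of every binary power permutation and the minimum distance of every binary cyclic code with two primitive nonzeros.  In particular, the worst crosscorrelation between distinct binary m-sequences of length $N$ is $N/\ell+O(N^{9/10+o(1)})$, where $\ell$ is the least prime factor of $N$.  The same method shows that every power permutation has differential uniformity $g^2/q+O(q^{3/4})$, and that almost all decimations have crosscorrelation at most $q^{5/6+o(1)}$.  The proofs rest on a form of Stepanov's method that loses nothing in small characteristic.
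\end{abstract}

\section{Introduction}
Two maximum length linear recursive sequences (m-sequences) of the same length differ by a decimation and a shift, and their crosscorrelation measures how hard it is for a receiver to tell them apart.
Throughout this paper, $F$ is a finite field of characteristic $p$ and order $q=p^n>2$, we write $N=q-1$, and $d$ is a positive integer with $\gcd(d,N)=1$.  Note that $(-1)^d=-1$ in $F$.
We call $d$ {\it degenerate} if it is a power of $p$ modulo $N$.
The notations $X=O(Y)$ and $X\ll Y$ mean that $|X|\leq CY$ for an absolute constant $C$.  No implied constant depends on $p$.

\begin{definition}[Weil sum $W_{F,d}(a)$]
Let $\Tr\colon F\to\F_p$ be the absolute trace, and let $\psi(x)=\exp(2\pi\sqrt{-1}\,\Tr(x)/p)$.  For $a\in F$ we set
\[
W_{F,d}(a)=\sum_{x\in F}\psi(x^d-ax).
\]
\end{definition}
These sums are real, and $W_{F,d}(0)=0$.  They carry the following information (see \cite{Katz}).
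\begin{itemize}
\item Two m-sequences of length $N$ with relative decimation $d$ have the crosscorrelation values $W_{F,d}(a)-1$ for $a\in\Fu$.
\item The numbers $W_{F,d}(a)$ form the Walsh spectrum of the power permutation $x\mapsto x^d$.  When $p=2$, its nonlinearity is $(q-\max_a|W_{F,d}(a)|)/2$.
\item When $p=2$, $d$ is nondegenerate, and $\alpha$ is a primitive element of $F$, the cyclic code with nonzeros $\alpha$ and $\alpha^d$ has the nonzero weights $(q-W_{F,d}(a))/2$.
\end{itemize}

Most work on these sums treats special decimations.  Niho's thesis \cite{Niho} proposed many of them.  Helleseth, Katz, and Li \cite{HKL} settled his last conjecture, which concerns $d=4(\sqrt q-1)+1$, and Xiong and Yan \cite{XY} have since found the value distribution for this $d$.
Much less is known about an arbitrary pair of m-sequences.
Weil's bound $|W_{F,d}(a)|\leq(d-1)\sqrt q$ for nondegenerate $d$ is trivial once $d\geq1+\sqrt q$ \cite[Section 8]{Katz}.
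The tables of Sarwate and Pursley \cite{SP} show that some binary pairs have crosscorrelation as large as a third of the length, and Tirkel \cite{Tirkel} observed that such peaks are tied to small factors of the length.

Over prime fields there are general bounds.
Bourgain \cite{Bourgain} used sum-product estimates to save an unspecified power of $p$ when $\gcd(d-1,p-1)<p^{1-\epsilon}$.
Bourgain, Cochrane, Paulhus, and Pinner \cite{BCPP} obtained $W_{\F_p,d}(a)\ll p^{89/92}$ when $\gcd(d-1,p-1)\leq\frac9{50}p^{16/23}$, and Cochrane and Pinner \cite{CP} extended this to general binomials.
Shparlinski and Voloch \cite{SV} proved that $W_{\F_p,d}(a)\ll p^{3/4}+d^{1/3}p^{2/3}$ for nondegenerate $d$.
Sum-product methods also apply in extension fields \cite{BC}, again with small unspecified savings.
We know of no published bound for general $d$ with a numerical exponent below $1$ in characteristic $2$, the case of most interest in applications.

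In this paper we show that a very large Weil sum has only one possible cause.  If $ax$ is conjugate to $x^d$ over $\F_p$, then the term $\psi(x^d-ax)$ equals $1$.  We prove that the remaining terms always cancel.

\begin{definition}[Trivial terms]
For $a\in\Fu$, let $Z_{F,d}(a)$ be the number of $x\in\Fu$ such that $ax=x^{dp^l}$ for some $l\geq0$.  Let
\[
g_{F,d}=\max_{0\leq l<n}\gcd(dp^l-1,N).
\]
\end{definition}
Thus $g_{F,d}$ is the order of the largest subgroup of $\Fu$ on which $x\mapsto x^d$ agrees with an automorphism of $F$.
Recall that the {\it differential uniformity} of $x\mapsto x^d$ is the largest number of solutions $x\in F$ of an equation $(x+a)^d-x^d=b$ with $a\in\Fu$ and $b\in F$.

\begin{theorem}\label{main}
For every $F$ and $d$, the following hold.
\begin{enumerate}[(i).]
\item $W_{F,d}(a)=Z_{F,d}(a)+O\big(q^{9/10}(\log q)^{1/5}\big)$ for every $a\in\Fu$.
\item Both $W_{F,d}(1)$ and $\max_a|W_{F,d}(a)|$ are $g_{F,d}+O\big(q^{9/10}(\log q)^{1/5}\big)$.
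\item The differential uniformity of $x\mapsto x^d$ is $g_{F,d}^2/q+O(q^{3/4})$.
\end{enumerate}
\end{theorem}
The exponent $9/10$ holds in every finite field, and it is smaller than the exponent $89/92$ quoted above for prime fields.  Maximizing over $d$ explains the peaks in the tables.

\begin{corollary}\label{worst}
Let $N=2^n-1$ with $n\geq3$, and let $\ell$ be the least prime factor of $N$.  The largest magnitude of a crosscorrelation value of two cyclically distinct binary m-sequences of length $N$ is
\[
\frac N\ell+O\big(N^{9/10}(\log N)^{1/5}\big).
\]
\end{corollary}
In particular, all such pairs of prime length have crosscorrelation at most $N^{9/10+o(1)}$.  For most decimations we obtain a better exponent.

\begin{theorem}\label{typical}
We have $\max_a|W_{F,d}(a)|\ll q^{5/6}(\log q)^{5/3}$ for all invertible residues $d$ modulo $N$, apart from a proportion that tends to $0$ as $q\to\infty$.
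\end{theorem}
We do not claim that these exponents are optimal.  The exponent in Theorem \ref{main}(i) cannot be lowered below $2/3$, because the Gold exponent $d=2^m+1$ over $\F_{2^{3m}}$ has $-q^{2/3}$ in its spectrum.

We use Stepanov's method of auxiliary polynomials, along the lines of the work of Heath-Brown and Konyagin \cite{HBK} on subgroups of $\F_p^*$.
The usual proof that the auxiliary polynomial is nonzero requires its degree to be less than $p$.  (See \cite{CCS} for a recent use of the method for sumsets in arbitrary finite fields.)
Here we reduce all exponents modulo $N$, and we bound from below the rank of a family of powers of $1-x$ modulo a power of $x$.
This rank is governed by the lowest $p$-ary digits of the exponents.  Multiplication by $p$ modulo $N$ rotates the digits, so the rank can be estimated by counting points of a plane lattice.
Theorem \ref{typical} then comes from a bound of Szemer\'edi--Trotter type for one particular set of points.
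Lewko \cite{Lewko} recently used the polynomial method to prove such a bound for arbitrary sets of points and lines.  In characteristic $p$ his bound includes the product of the sizes of the two sets divided by $p$, so it gives no information in characteristic $2$.

This paper is organized as follows.
Section \ref{incidence} bounds the Weil sums in terms of incidences between certain points and lines.
Section \ref{relations} introduces the {\it relations} of an exponent, which express it as a fraction, and treats the exponents that have a short relation.
Section \ref{auxiliary} constructs the auxiliary polynomial.
Section \ref{counting} uses it to count incidences when there is no short relation, and completes the proofs.

\section{A Related Incidence Problem}\label{incidence}
From now on $F$ and $d$ are fixed, and we drop them from the notations $W(a)$, $Z(a)$, and $g$.

\begin{definition}[Points and lines]
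A {\it point} is an element of $F\setminus\{0,1\}$, and a {\it line} is a pair $(u,v)\in\Fu\times\Fu$.  The point $x$ {\it lies on} the line $(u,v)$ if
\[
ux^d+v(1-x)^d=1.
\]
We write $V(u,v)$ for the number of points on $(u,v)$.
\end{definition}
The injective map $x\mapsto(x^d,(1-x)^d)$ turns these into ordinary points and lines of $F^2$.  So two distinct points lie on at most one common line.

For $u\in F$, let $M(u)$ be the number of $x\in F$ with $x^d+(1-x)^d=u$.
Then $M(0)=0$, $M(1)=V(1,1)+2$, and $M(u)=V(1/u,1/u)$ for all other $u$.
Substituting $-ax$ for $x$ shows that the differential uniformity of $x\mapsto x^d$ is $\max_uM(u)$.
The following identity is standard \cite[Corollary 7.4]{Katz}.

\begin{lemma}\label{fourth}
We have $\sum_{a\in\Fu}W(a)^4=q^2\sum_{u\in\Fu}M(u)^2$.
\end{lemma}

The next lemma adapts the passage from sixth moments to collinear triples that Murphy, Rudnev, Shkredov, and Shteinikov \cite{MRSS} use for multiplicative subgroups.

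\begin{lemma}\label{sixth}
For every $a\in\Fu$,
\[
|W(a)-1|^6\leq q^2N\Big(4N^2+\sum_{u,v\in\Fu}V(u,v)^3\Big).
\]
\end{lemma}
\begin{proof}
Let $T$ be the number of $(x_1,\ldots,x_6)\in(\Fu)^6$ with
\[
x_1+x_2+x_3=x_4+x_5+x_6\quad\text{and}\quad x_1^d+x_2^d+x_3^d=x_4^d+x_5^d+x_6^d.
\]
By orthogonality, $\sum_{b,c\in F}|\sum_{x\in\Fu}\psi(bx^d-cx)|^6=q^2T$.
The inner sum equals $W(a)-1$ for the $N$ pairs $(b,c)=(t^d,at)$ with $t\in\Fu$, so $N|W(a)-1|^6\leq q^2T$.
Let $T'$ count the solutions that also satisfy $x_1x_2x_3=x_4x_5x_6$.
A product has $N$ possible values, so the Cauchy--Schwarz inequality gives $T\leq NT'$.  Hence $|W(a)-1|^6\leq q^2T'$.

A sextuple with $x_1x_2x_3=x_4x_5x_6$ can be written in exactly one way as $(s_1t_2,\,s_2,\,s_3t_1,\,s_1,\,s_2t_1,\,s_3t_2)$ with $s_1,s_2,s_3,t_1,t_2\in\Fu$.  Our two equations become
\[
s_1(t_2-1)+s_2(1-t_1)+s_3(t_1-t_2)=0
\]
and the same equation with every variable raised to the $d$th power.
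There are $N^3$ solutions with $t_1=t_2=1$.
If exactly two of $t_1,t_2,1$ coincide, then two specified $s_k$ coincide, and this accounts for at most $3N^3$ solutions.

For any other solution, put $x=(1-t_2)/(t_1-t_2)$ and $y=(1-t_2^d)/(t_1^d-t_2^d)$.  Neither is $0$ or $1$, and
\begin{align*}
xt_1+(1-x)t_2&=1, & xs_1+(1-x)s_2&=s_3,\\
yt_1^d+(1-y)t_2^d&=1, & ys_1^d+(1-y)s_2^d&=s_3^d.
\end{align*}
So $x$, $xt_1$, and $xs_1/s_3$ are points on the line $\big(y/x^d,(1-y)/(1-x)^d\big)$.
These three points and $s_3$ determine the solution.  Thus $T'\leq4N^3+N\sum_{u,v}V(u,v)^3$.
\end{proof}

\section{Relations of an Exponent}\label{relations}
Replacing $d$ by $dp^l$ does not change $W(a)$, $Z(a)$, $g$, or the differential uniformity.  This suggests the following measure of how simple an exponent is.

\begin{definition}[Relation]
A {\it relation} is a pair of integers $(i,j)$ with $0<i<N$ such that $idp^l\equiv j\pmod N$ for some $l\geq0$.  It is {\it reduced} if $p\nmid ij$.
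For positive real numbers $I$ and $J$, we say that $d$ is {\it $(I,J)$-free} if it has no relation with $i<I$ and $|j|<J$.
\end{definition}
Every relation has $j\neq0$.
Since $p^n\equiv1\pmod N$, removing all factors of $p$ from $i$ and from $j$ turns any relation into a reduced one.
We write $\|t\|$ for the distance from an integer $t$ to $N\Z$.

\begin{lemma}\label{lattice}
Suppose that $d$ is $(I,J)$-free, and fix $l\geq0$.  Let $i$ run through $B$ consecutive integers and $t$ through $L$ consecutive integers.  Then the number of pairs $(i,t)$ with $idp^l\equiv t\pmod N$ is at most
\[
2+\frac BI+\frac LJ+\frac{2BL}N.
\]
\end{lemma}
\begin{proof}
The solutions of the congruence form a lattice of determinant $N$.  Suppose that $\nu\geq2$ of them lie in the given box.
If they are not collinear, then Pick's theorem shows that their convex hull has area at least $(\nu-2)N/2$, so $\nu\leq2+2BL/N$.
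If they are collinear, then they form an arithmetic progression whose difference is a nonzero lattice vector $(i,j)$ with $i\geq0$.
If $i=0$ or $i\geq N$, then one coordinate of this vector has magnitude at least $N$, so $\nu\leq1+BL/N$.
Otherwise $(i,j)$ is a relation.  Then $i\geq I$ or $|j|\geq J$, so $\nu\leq1+\max(B/I,L/J)$.
\end{proof}

The next two lemmata treat exponents with a short relation by classical means.
Let $g_l=\gcd(dp^l-1,N)$, and let $Z_l(a)$ be the number of $x\in\Fu$ with $x^{dp^l-1}=a$.  Then $Z_l(a)\in\{0,g_l\}$ and $Z_l(1)=g_l$.

\begin{lemma}\label{weil}
Let $(i,j)$ be a reduced relation with $idp^l\equiv j\pmod N$.  Let $\epsilon=1$ if $i=j$, and let $\epsilon=0$ otherwise.  Then for every $a\in\Fu$,
\[
|W(a)-1-\epsilon Z_l(a)|\leq(i+|j|)\sqrt q.
\]
\end{lemma}
\begin{proof}
Put $e=dp^l$.  As $c$ and $t$ run through $\Fu$, the product $ct^i$ takes each value in $\Fu$ exactly $N$ times.  So
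\[
W(a)-1=\frac1N\sum_{c\in\Fu}\sum_{t\in\Fu}\psi(c^et^j-act^i).
\]
If $i=j$ and $c^{e-1}=a$, then the inner sum equals $N$.
In every other case its argument is a nonconstant Laurent polynomial whose poles have orders prime to $p$.
Weil's bound \cite{Weil} (see \cite{MM} for rational functions) then says that the inner sum has magnitude at most $(i+|j|)\sqrt q$.
\end{proof}

\begin{lemma}\label{bezout}
We have $M(1)\geq g^2/q-O(\sqrt q)$.  If $(i,j)$ is a reduced relation, then $M(u)\leq g^2/q+O(i|j|+\sqrt q)$ for every $u\in\Fu$.
\end{lemma}
\begin{proof}
Let $C$ be a coset of the subgroup of order $g_l$ in $\Fu$.
Expand its indicator function in multiplicative characters, and recall that $|\sum_{x\neq0,1}\chi(x)\chi'(1-x)|\leq\sqrt q$ unless both $\chi$ and $\chi'$ are trivial.  This gives
\begin{equation}\label{cyclotomic}
\card{\{x\in C:1-x\in C\}}=g_l^2/q+O(\sqrt q).
\end{equation}
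When $C$ is the subgroup itself, each such $x$ satisfies $x^{dp^l}+(1-x)^{dp^l}=1$, so it is counted by $M(1)$.  This proves the first claim.

For the second, let $e=dp^l$ satisfy $ie\equiv j\pmod N$, and put $w=u^{p^l}$.  We must count the $x\neq0,1$ with $x^e+(1-x)^e=w$.

Suppose that $i\neq j$.  With $y=x^e$, each solution gives a common point of the curves
\[
y^i=x^j\qquad\text{and}\qquad(w-y)^i=(1-x)^j,
\]
which have bidegree $(|j|,i)$ in ${\mathbb P}^1\times{\mathbb P}^1$.
Let $h=\gcd(i,j)$.  Over the algebraic closure of $F$, each component of the first curve is parameterized by $x=t^{i/h}$, $y=ct^{j/h}$ for some $c\neq0$.
If it lay on the second curve, then we would have $(w-ct^{j/h})^i=(1-t^{i/h})^j$ identically.
Since $p\nmid ij$, the right side has order $j$ at $t=1$, while the left side has order $0$ or $i$.
So the curves have no common component, and by B\'ezout's theorem they have at most $2i|j|$ common points.

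Suppose that $i=j$.  Then $\zeta=x^{e-1}$ and $\zeta'=(1-x)^{e-1}$ are $i$th roots of unity, and $\zeta x+\zeta'(1-x)=w$.
Each pair with $\zeta\neq\zeta'$ yields at most one $x$, so these pairs yield at most $i^2$ solutions in all.
If $\zeta=\zeta'$, then both equal $w$, and \eqref{cyclotomic} bounds the number of such $x$.
\end{proof}

\section{The Auxiliary Polynomial}\label{auxiliary}
For $i\geq0$, let $e_i$ be the least nonnegative residue of $-id$ modulo $N$.  Then $c^{e_i}=c^{-id}$ for every $c\in\Fu$.
In this section $x$ and $y$ are indeterminates.
Subsection \ref{powers} finds many independent powers of $1-x$, and Subsection \ref{construction} builds the auxiliary polynomial from them.

\subsection{Independent powers of $1-x$}\label{powers}

\begin{lemma}\label{digits}
Let $Q$ be a power of $p$ (possibly $1$), and let $k$ be a positive integer.  Let $\Lambda$ be a set of nonnegative integers that are distinct modulo $pQ$, with at most $k$ of them in each class modulo $Q$.  Then the polynomials $(1-x)^\lambda$ with $\lambda\in\Lambda$ are linearly independent over $F$ modulo $x^{kQ}$.
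\end{lemma}
\begin{proof}
Put $z=1-x$, so that $x^{kQ}=(1-z^Q)^k$.  Suppose that this divides a linear combination $f$ of the $z^\lambda$.
Write $f=\sum_{0\leq\rho<Q}z^\rho f_\rho(z^Q)$.
Since $1,z,\ldots,z^{Q-1}$ is a basis of $F[z]$ over $F[z^Q]$, each $f_\rho(w)$ is divisible by $(1-w)^k$.
Now $f_\rho(w)=\sum_sc_sw^s$ has at most $k$ terms, and their exponents $s$ are distinct modulo $p$.
Applying $(w\frac{\partial}{\partial w})^h$ and setting $w=1$ gives $\sum_sc_ss^h=0$ for $0\leq h<k$.
This Vandermonde system forces every $c_s$ to vanish.
\end{proof}

\begin{lemma}\label{rank}
Suppose that $d$ is $(I,J)$-free, and let $A$, $B$, and $P$ be positive integers with $A,P\leq N$.  Then there is a set $S$ of pairs of integers $(j,m)$ with $0\leq j<B$ and $0\leq m<A$ such that the polynomials $(1-x)^{e_j+m}$ for $(j,m)\in S$ are linearly independent modulo $x^P$, and
\[
\card S\geq\frac1{54}\min\Big\{AB,\ AI,\ \frac{BPJ}N,\ P\Big\}.
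\]
\end{lemma}
\begin{proof}
Let $Q$ be any divisor of $q$, and let $0\leq\rho<Q$.  We first count the pairs $(j,m)$ with $e_j+m\equiv\rho\pmod Q$.
Put $Q'=q/Q$, and write $e_j+m=\rho+Qs$.  Then $0\leq s<2Q'$, because $e_j+m<2q$.
Since $QQ'\equiv1\pmod N$, we have
\[
-jdQ'\equiv(\rho-m)Q'+s\pmod N.
\]
The integer on the right lies in a fixed range of $2AQ'$ consecutive integers, and each of its values arises from at most two pairs $(m,s)$.
As $Q'$ is a power of $p$ and $2AQ'\leq4AN/Q$, Lemma \ref{lattice} shows that the number of pairs $(j,m)$ is at most
\begin{equation}\label{class}
4+\frac{2B}I+\frac{8AN}{QJ}+\frac{16AB}Q.
\end{equation}

Now let $Q$ be the power of $p$ with $Q\leq P<pQ$, and let $k=\lfloor P/Q\rfloor$.  Then $pQ$ divides $q$, and $P/2\leq kQ\leq P$.  Put
\[
\mu=4+\frac{2B}I+\frac{16AN}{PJ}+\frac{32AB}P.
\]
By \eqref{class}, a class modulo $pQ$ contains $e_j+m$ for at most $\mu$ pairs, and a class modulo $Q$ does so for at most $k\mu$ pairs.
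So if $\nu$ pairs fall in a given class modulo $Q$, we can select $\lceil\nu/\mu\rceil$ of them that fall in distinct classes modulo $pQ$, and $\lceil\nu/\mu\rceil\leq k$.
Let $S$ consist of all the selected pairs.
Lemma \ref{digits} gives the independence.  We have $\card S\geq AB/\mu$, which implies the stated bound.
\end{proof}

\subsection{Construction}\label{construction}
The following proposition is the key to both of our theorems.

\begin{proposition}\label{key}
Let $A$, $K$, $P$, and $r$ be positive integers with $A,P\leq N$.  Suppose that $d$ is $(I,J)$-free and that $\|id\|\geq P$ for $0<i<K$.  Let $\cL$ be a set of $R$ lines, where
\[
1296A^2R<r\min\Big\{ArK,\ AI,\ \frac{rKPJ}N,\ P\Big\}.
\]
Then fewer than $3N/A$ points lie on $r$ or more lines of $\cL$.
\end{proposition}
\begin{proof}
Put $B=rK$, and take $S$ from Lemma \ref{rank}.  Our hypothesis gives $r\card S>24A^2R$.
Let $\cB$ be the family of the $rK^2\card S$ polynomials
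\begin{equation}\label{basis}
y^k(1-y)^jx^{e_i}(1-x)^{e_j+m}
\end{equation}
with $B\leq k<2B$, $k-K<i\leq k$, and $(j,m)\in S$.
Each has degree less than $3N$ in $x$ and less than $3rK$ in $y$.

We claim that $\cB$ is linearly independent.
Given a nontrivial dependence, let $k$ be the least index that occurs in it, and extract the coefficient of $y^k$.
We obtain $\sum_{k-K<i\leq k}x^{e_i}f_i(x)=0$, where the $f_i$ are linear combinations of the $(1-x)^{e_j+m}$ with $(j,m)\in S$, not all trivial.
By the choice of $S$, a nontrivial combination vanishes to order less than $P$ at $x=0$.
For distinct $i$ and $i'$ in this range, we have $|e_i-e_{i'}|\geq\|(i-i')d\|\geq P$.
So the nonzero summands vanish to distinct orders at $x=0$, which is impossible.  This proves the claim.

Put $\Theta_{i,j}=y^ix^{e_i}(1-y)^j(1-x)^{e_j}$, so that \eqref{basis} equals $y^{k-i}(1-x)^m\Theta_{i,j}$.
Suppose that the point $x_0$ lies on the line $(u,v)$, and let $y_0=ux_0^d$.
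Then $1-y_0=v(1-x_0)^d$.  So $y_0\notin\{0,1\}$, and
\begin{equation}\label{value}
\Theta_{i,j}(x_0,y_0)=u^iv^j.
\end{equation}

For a polynomial $f(x,y)$, let $f^{[\alpha,\beta]}$ be its Hasse derivative, that is, the coefficient of $\xi^\alpha\eta^\beta$ in $f(x+\xi,y+\eta)$.
For all $b,c\geq0$, the binomial theorem shows that the $\alpha$th Hasse derivative of $x^b(1-x)^c$, multiplied by $(x-x^2)^\alpha$, is
\[
x^b(1-x)^c\sum_{\gamma=0}^\alpha\binom b\gamma\binom c{\alpha-\gamma}(1-x)^\gamma(-x)^{\alpha-\gamma}.
\]
The last sum has degree at most $\alpha$, and the same formula holds in $y$.
So if $f$ is the polynomial \eqref{basis}, and if $0\leq\alpha<A$ and $0\leq\beta<3K$, then
\begin{equation}\label{derivative}
(x-x^2)^\alpha(y-y^2)^\beta f^{[\alpha,\beta]}=h_{f,\alpha,\beta}\,\Theta_{i,j},
\end{equation}
where the polynomial $h_{f,\alpha,\beta}$ has degree less than $2A$ in $x$ and less than $4K$ in $y$.

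Write $i(f)$ and $j(f)$ for the indices $i$ and $j$ of $f\in\cB$.  We seek coefficients $c_f\in F$ such that
\[
\sum_{f\in\cB}c_f\,u^{i(f)}v^{j(f)}h_{f,\alpha,\beta}=0\quad\text{in }F[x,y]
\]
for all $(u,v)\in\cL$, $0\leq\alpha<A$, and $0\leq\beta<3K$.
This is a system of at most $R\cdot A\cdot3K\cdot2A\cdot4K=24A^2K^2R$ homogeneous linear equations in $rK^2\card S$ unknowns, so it has a nonzero solution.
By the claim, $\Phi=\sum_fc_ff$ is not zero.
By \eqref{value} and \eqref{derivative}, whenever $x_0$ lies on $(u,v)\in\cL$, we have
\[
\Phi^{[\alpha,\beta]}(x_0,ux_0^d)=0\qquad\text{for }0\leq\alpha<A\text{ and }0\leq\beta<3K.
\]

Now let $x_0$ lie on $r$ lines of $\cL$.  These lines have distinct values of $u$, since $u$ and $x_0$ determine $v$.
So for each $\alpha<A$, the polynomial $\Phi^{[\alpha,0]}(x_0,y)$ vanishes to order at least $3K$ at $r$ distinct values of $y$.
Its degree is less than $3rK$, so it is zero.
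Hence $(x-x_0)^A$ divides $\Phi$.
Since $\Phi$ has degree less than $3N$ in $x$, there are fewer than $3N/A$ such points $x_0$.
\end{proof}

\section{Counting Incidences}\label{counting}
We apply Proposition \ref{key} in two ways.  Subsection \ref{arbitrary} takes $r=1$ and treats every exponent.  Subsection \ref{most} uses all values of $r$ and gives a stronger bound for typical exponents.

\subsection{Arbitrary exponents}\label{arbitrary}

\begin{lemma}\label{cover}
Let $A$ and $R$ be positive integers, and suppose that $d$ is $(G,AG)$-free for some $G>2592AR$.  Then the union of any $R$ lines contains fewer than $3N/A$ points.
\end{lemma}
\begin{proof}
Since $G>1$, freeness gives $AG\leq\|d\|\leq N$.
Let $K$ be the least positive integer with $\|Kd\|<AG$, so that $2\leq K\leq N$.
We have $K\geq G$, by freeness if $K<N$, and because $G\leq N$ if $K=N$.
Let $P$ be the minimum of $\|id\|$ for $0<i<K$, attained at $i_0$.  Then $AG\leq P\leq N$.

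Choose $j_0\equiv i_0d$ and $j_1\equiv Kd$ modulo $N$ with $|j_0|=P$ and $|j_1|<P$.
Then $Kj_0-i_0j_1$ is a multiple of $N$, and it is not zero because $|i_0j_1|<KP$.
Hence $N\leq2KP$.
So with $r=1$, $I=G$, and $J=AG$, the minimum in Proposition \ref{key} is at least $AG/2$, which exceeds $1296A^2R$.
\end{proof}

\begin{proposition}\label{energy}
Let $H$ be the least value of $\max(i,|j|)$ over all relations $(i,j)$.  Then
\[
\sum_{u\in\Fu}M(u)^2\ll\frac{q^2\log q}H\qquad\text{and}\qquad\max_a|W(a)|\ll q\Big(\frac{\log q}H\Big)^{1/4}.
\]
\end{proposition}
\begin{proof}
We claim that the union of any $R\geq1$ lines contains $O(N\sqrt{R/H})$ points.
Put $A=\lfloor\sqrt{H/R}/60\rfloor$.  If $A=0$, then the claim is trivial.
Otherwise it follows from Lemma \ref{cover} with $G=H/A$, since $d$ is $(H,H)$-free and $G\geq3600AR$.

List the numbers $M(u)$ for $u\in\Fu$ as $M_1\geq M_2\geq\cdots\geq M_N$.
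No two of the lines $(1/u,1/u)$ share a point, and $H\leq N$.  So the claim gives $RM_R\leq M_1+\cdots+M_R\ll N\sqrt{R/H}$.
Thus $M_R^2\ll N^2/(HR)$, and summing over $R$ proves the first bound.
The second follows from Lemma \ref{fourth}.
\end{proof}

\subsection{Typical exponents}\label{most}

\begin{definition}[Skewness]
The {\it skewness} of $d$ is the largest value $D$ of $N/(i|j|)$ over all relations $(i,j)$.
\end{definition}
Note that $D\geq1$, and that $d$ is $(I,J)$-free whenever $IJ\leq N/D$.

\begin{proposition}\label{ST}
Any $R$ lines have $O\big((DNR)^{2/3}\log q\big)$ incidences with the points.  Consequently $\max_a|W(a)|\ll D^{1/3}q^{5/6}(\log q)^{2/3}$.
\end{proposition}
\begin{proof}
Put $Y=(DNR)^{2/3}$, and let $\nu_r$ be the number of points on at least $r$ of the lines.
The number of incidences is $\sum_{r=1}^N\nu_r$, so for the first claim it suffices to show that $r\nu_r\ll Y$.

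Two points lie on at most one common line, so the Cauchy--Schwarz inequality gives $r\nu_r\leq\nu_r\sqrt R+R$.  Also $R\leq N^2$.
If $r\geq2\sqrt R$, then it follows that $r\nu_r\leq2R\leq2Y$.
If $R\geq N^2/D^4$, then it follows that $r\nu_r\leq2N\sqrt R\leq2Y$.

So assume that $r<2\sqrt R$ and $R<N^2/D^4$, and put $A=\lfloor rN/(200Y)\rfloor$.
If $A=0$, then $r\nu_r\leq rN<200Y$.  Otherwise
\[
1\leq Ar\leq\frac{RN}{50Y}\leq\frac N{D^2},
\]
so that
\[
K=\left\lfloor\frac1D\sqrt{\frac N{Ar}}\right\rfloor\qquad\text{and}\qquad P=\left\lfloor\sqrt{NAr}\right\rfloor
\]
are positive integers, and $A,K,P\leq N$.
For $0<i<K$ we have $\|id\|\geq N/(DK)\geq P$.
With $I=rK$ and $J=N/(DrK)$, the minimum in Proposition \ref{key} is $\min\{ArK,P/D\}$, which is at least $\sqrt{NAr}/(2D)$.
The hypothesis of that proposition therefore holds if $2592A^{3/2}DR<r^{3/2}N^{1/2}$.
This is true by the choice of $A$, because $200^{3/2}>2592$.
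Hence $\nu_r<3N/A\ll Y/r$, and the first claim is proved.

Now list the numbers $V(u,v)$ as $V_1\geq V_2\geq\cdots\geq V_{N^2}$.
The first claim gives $RV_R\ll(DNR)^{2/3}\log q$, so $V_R^3\ll D^2N^2(\log q)^3/R$.
Thus $\sum_{u,v}V(u,v)^3\ll D^2N^2(\log q)^4$, and Lemma \ref{sixth} gives the second claim.
\end{proof}

\begin{lemma}\label{rare}
The proportion of invertible residues $d$ modulo $N$ whose skewness exceeds $(\log q)^3$ tends to $0$ as $q\to\infty$.
\end{lemma}
\begin{proof}
Put $X=N/(\log q)^3$.  Such a $d$ satisfies $idp^l\equiv j\pmod N$ for some $i,j,l$ with $0<i|j|<X$ and $0\leq l<n$.
Given $i$, $j$, and $l$, this congruence has $h=\gcd(i,N)$ solutions $d$ if $h\mid j$, and none otherwise.
For each divisor $h$ of $N$, there are $O(Xh^{-2}\log q)$ such pairs $(i,j)$ with both entries divisible by $h$.
So the number of these $d$ is
\[
\ll nX\log q\sum_{h\mid N}\frac1h\ll\frac N{\log q}\cdot\frac N{\varphi(N)},
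\]
where $\varphi$ is Euler's function.
Since $N/\varphi(N)\ll\log\log N$ for large $N$, this is $o(\varphi(N))$.
\end{proof}

\subsection{Conclusion}
Theorem \ref{typical} follows at once from Proposition \ref{ST} and Lemma \ref{rare}.  It remains to prove Theorem \ref{main} and its corollary.

\begin{proof}[Proof of Theorem \ref{main}]
After multiplying $d$ by a power of $p$, we may assume that $g=g_0$.
For $0<l<n$, the number $\gcd(g_0,g_l)$ divides both $p^l-1$ and $N$.  So it divides $p^{\gcd(l,n)}-1$, which is less than $\sqrt q$.
As $g_0$ and $g_l$ divide $N$, we get $g_l^2\leq g_0g_l\leq N\sqrt q$, and so $g_l\leq q^{3/4}$.  Therefore
\begin{equation}\label{Z}
Z(a)=Z_0(a)+O(q^{3/4}\log q).
\end{equation}

Proof of part (i): If $g>q^{3/4}$, then apply Lemma \ref{weil} to the reduced relation $(N/g,N/g)$ with $l=0$.  It gives $W(a)=Z_0(a)+O(q^{3/4})$, and \eqref{Z} finishes this case.
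If $g\leq q^{3/4}$, then $Z(a)\ll q^{3/4}\log q$, so we need only bound $W(a)$.
Let $H$ be as in Proposition \ref{energy}; it is attained by a reduced relation.
Lemma \ref{weil} and Proposition \ref{energy} give
\[
W(a)\ll q^{3/4}+H\sqrt q\qquad\text{and}\qquad W(a)\ll q\Big(\frac{\log q}H\Big)^{1/4}.
\]
We use the first bound if $H\leq q^{2/5}(\log q)^{1/5}$, and the second otherwise.
In both cases $W(a)\ll q^{9/10}(\log q)^{1/5}$.

Proof of part (ii): This follows from part (i) and \eqref{Z}, because $0\leq Z_0(a)\leq g=Z_0(1)$.

Proof of part (iii): Lemma \ref{bezout} gives the lower bound.
For the upper bound, put $A=\lceil q^{1/4}\rceil$ and $G=3000A$.
If $d$ is $(G,AG)$-free, then Lemma \ref{cover} with $R=1$ gives $M(u)\leq3N/A+2\ll q^{3/4}$ for every $u$.
Otherwise there is a reduced relation with $i|j|<AG^2\ll q^{3/4}$, and Lemma \ref{bezout} gives $M(u)\leq g^2/q+O(q^{3/4})$.
\end{proof}

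\begin{proof}[Proof of Corollary \ref{worst}]
Pairs of cyclically distinct m-sequences correspond to nondegenerate $d$.  For these, $g$ is a proper divisor of $N$, so $g\leq N/\ell$.  Theorem \ref{main}(ii) now gives the upper bound.

The lower bound is trivial unless $N/\ell>\sqrt q$, so assume this.
The numbers $1+N/\ell$ and $1+2N/\ell$ are not both divisible by $\ell$.  Let $d$ be one that is not, so that $\gcd(d,N)=1$.
Since $\ell\geq3$, we have $d\not\equiv1\pmod N$.
If $d\equiv2^l\pmod N$ with $0<l<n$, then $N/\ell$ would divide $2^{\gcd(l,n)}-1$, which is less than $\sqrt q$.
So $d$ is nondegenerate and has $g=N/\ell$, and Theorem \ref{main}(ii) gives the lower bound.
\end{proof}

\end{document}
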